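\documentclass{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bu}{\mathbf{u}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

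\begin{document}

\title[Hydrostatic approximation for non-convex profiles]{On the hydrostatic approximation of the Euler equations for non-convex velocity profiles}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In Sobolev regularity, the hydrostatic approximation of the two-dimensional Euler equations is known to hold for strictly convex velocity profiles, and to fail near certain unstable ones. We show that convexity can be replaced by spectral stability. If the Rayleigh equation of each vertical profile has no growing or neutral mode, then the hydrostatic Euler equations are locally well-posed in Sobolev spaces and the hydrostatic limit holds with rate $\eps^2$. The profiles may have any number of inflection points and of non-degenerate interior extrema. The proof views the stream function as a velocity average of the vorticity. It extends to this setting the gain of one derivative for kinetic averaging operators used in [D. Han-Kwan, \emph{Anal. PDE}, 2019].
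\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We study an ideal incompressible fluid in a periodic channel of small width $\eps$. Once the vertical coordinate and the vertical velocity have been divided by $\eps$, the Euler equations become
\begin{equation}\label{euler}
\left\{
\begin{aligned}
&\pa_t u+u\pa_x u+v\pa_y u+\pa_x p=0,\\
&\eps^2(\pa_t v+u\pa_x v+v\pa_y v)+\pa_y p=0,\\
&\pa_x u+\pa_y v=0,\qquad v|_{y=0,1}=0,
\end{aligned}
\right.
\end{equation}
in $\Omega=\T\times(0,1)$, with $\T=\R/2\pi\Z$. For $\eps=0$ these are the \emph{hydrostatic Euler equations}, see \cite{Lions}.

The flux $\int_0^1u\,dy$ is constant, and we set it to zero by a Galilean transformation. Let $G_\alpha=(\alpha^2-\pa_y^2)^{-1}$, with Dirichlet conditions on $(0,1)$. In terms of the vorticity $\omega=\pa_yu-\eps^2\pa_xv$, the system reads, for all $\eps\geq0$,
\begin{equation}\label{vort}
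\pa_t\omega+\bu\cdot\nabla\omega=0,\qquad
\bu=(u,v)=\bu_\eps[\omega]:=(-\pa_y,\pa_x)\,G_{\eps D_x}\omega .
\end{equation}
We write $H^m=H^m(\Omega)$ and consider two questions.

\noindent$\bullet$ \emph{The Cauchy problem.} For which data is \eqref{vort} with $\eps=0$ locally well-posed in $H^m$?

\noindent$\bullet$ \emph{The hydrostatic limit.} For which data do the solutions of \eqref{vort} stay bounded in $H^m$ on a fixed time interval, and converge, as $\eps\to0$?

The difficulty is the same in both. The operator $G_{\eps D_x}$ gains no derivative in $x$ uniformly in $\eps$, so the term $v\pa_y\omega$ loses one derivative.

Analytic regularity compensates for this loss \cite{KTVZ}. In Sobolev regularity, the classical assumption is the \emph{Rayleigh condition} $\pa_y^2u\neq0$. Under it, Brenier \cite{Br99} constructed solutions, Grenier \cite{Gr99} and Brenier \cite{Br03} justified the limit, and Masmoudi and Wong \cite{MW} developed the $H^m$ theory. The mechanism is an exact cancellation in an energy with weight $1/\pa_y^2u$. Related energies were used for inviscid boundary layers in \cite{Gr00}, and convexity was combined with analyticity in \cite{KMVW}. In the other direction, the limit fails near certain unstable shear flows \cite{Gr99}, and the hydrostatic equations are ill-posed near such flows, as shown by Renardy \cite{Ren} and by Han-Kwan and Nguyen \cite{HKN}. We refer to \cite{BCZE} for a recent account.

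These results leave open the case of profiles which are stable but not convex. Even the neighbourhood of the Couette flow $u=y$ is not covered. The closest work we know is that of Teshukov \cite{Te85,Te92} on the long wave equations with a free surface. For strictly monotone profiles he introduced a hyperbolicity condition, and used Riemann invariants to treat the Cauchy problem; see \cite{KC} for its relation to the classical stability criteria. That theory concerns the limit equations. To our knowledge, the hydrostatic limit has not been justified for Sobolev data beyond the Rayleigh condition, and there is no Sobolev theory for profiles which are neither convex nor monotone.

We answer both questions positively under a pointwise spectral stability condition, with no assumption of convexity, monotonicity or smallness.

The starting point comes from kinetic theory. In \cite{HK}, Han-Kwan propagates the regularity of velocity moments for Vlasov equations. The key fact \cite[Section 6]{HK}, which goes back to Han-Kwan and Rousset \cite{HKR}, is that the averaging operator
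\begin{equation}\label{K}
\mathsf H\longmapsto\int_0^t\!\!\int(\pa_x\mathsf H)\big(s,x-(t-s)\mathsf a(\mathsf v)\big)\,\mathsf U(t,s,x,\mathsf v)\,d\mathsf v\,ds
\end{equation}
is bounded on $L^2_{t,x}$, in spite of the derivative, when $\mathsf U$ is smooth and decaying and $\mathsf a$ is a suitable diffeomorphism onto its image. Now linearize the hydrostatic equations at a shear flow $U(y)$. Up to a term coming from the data, the stream function $\phi=G_0\omega$ of the perturbation satisfies
\begin{equation}\label{duhamel}
\phi(t,x,y)=-\int_0^t\!\!\int_0^1(\pa_x\phi)\big(s,x-(t-s)U(y'),y'\big)\,G_0(y,y')U''(y')\,dy'\,ds .
\end{equation}
This has the structure of \eqref{K}. The height plays the role of the velocity, the profile is the advection field, and the stream function is a moment. The loss of derivative should therefore be only apparent, whatever the sign of $U''$.

The estimate of \cite{HK} cannot be applied as it stands, for two main reasons. First, $U$ need not be one to one, and \eqref{K} is in general unbounded when $\mathsf a$ has a critical point. We shall see that the self-consistent term of the equation restores enough smoothing there. Second, the operator in \eqref{duhamel} is not small, even for short times. Stability is needed to deal with this, as the Penrose condition is needed in \cite{HKR}.

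\section{Main results}

\subsection{The stability condition}

A \emph{profile} is a real function $U\in C^4([0,1])$. It is \emph{non-degenerate} if
\begin{equation}\label{nondeg}
U'(0)\,U'(1)\neq0\qquad\text{and}\qquad|U'|+|U''|>0\ \text{ on }[0,1].
\end{equation}
For $c\in\C$ we set $Z_c=\{y\in[0,1]:\ U(y)=c,\ U'(y)=0\}$.

Let $U$ be non-degenerate and $\alpha\in\R$. A \emph{mode of wavenumber $\alpha$} is a pair $(c,\phi)$, with $\im c\geq0$ and $\phi\in H^1_0(0,1)\setminus\{0\}$, which solves the Rayleigh equation
\begin{equation}\label{rayleigh}
\phi''-\alpha^2\phi=\frac{U''\phi}{U-c-i0}\qquad\text{in }\mathcal D'\big((0,1)\setminus Z_c\big).
\end{equation}
The right-hand side is the limit of $U''\phi/(U-c-i\eta)$ as $\eta\to0^+$, which exists because $\phi$ is H\"older continuous. The mode is \emph{growing} if $\im c>0$ and \emph{neutral} if $c$ is real. Neutral modes correspond to the embedded eigenvalues of the literature on inviscid damping \cite{WZZ}.

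\begin{definition}\label{def-stable}
A profile $U$ is \emph{$\alpha$-stable} if one of the following holds:
\begin{itemize}
\item $U$ is non-degenerate and has no mode of wavenumber $\alpha$;
\item $U''$ does not vanish on $[0,1]$.
\end{itemize}
It is \emph{stable} if it is $\alpha$-stable for every $\alpha\in\R$.
\end{definition}

For $\alpha=0$ the first alternative is an explicit condition of Penrose type on the function $c\mapsto\int_0^1(U-c)^{-2}dy$, see Proposition~\ref{prop-penrose}.

\subsection{Statement of the main results}

Below, $m_0$ is an absolute integer, fixed in Section~\ref{sec-end}, and
$$
E^m_T=L^\infty(0,T;H^m)\cap C([0,T];H^{m-1}).
$$

\begin{theorem}\label{thm1}
Let $m\geq m_0$ be an integer, $\omega_0\in H^m$ and $(u_0,v_0)=\bu_0[\omega_0]$. Assume that $u_0(x,\cdot)$ is $0$-stable for every $x\in\T$. Then there are $T,\delta,C>0$ with the following property. Every datum at distance at most $\delta$ from $\omega_0$ in $H^m$ generates a unique solution in $E^m_T$ of \eqref{vort} with $\eps=0$, and any two of these solutions satisfy
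\begin{equation}\label{lip}
\sup_{[0,T]}\|\omega^1-\omega^2\|_{H^1}\leq C\|\omega^1(0)-\omega^2(0)\|_{H^1}.
\end{equation}
\end{theorem}

For $\eps>0$, \eqref{vort} is the usual two-dimensional Euler equation, which is globally well-posed in $H^m$.

\begin{theorem}\label{thm2}
Let $m\geq m_0$ be an integer and let $\omega\in E^m_T$ solve \eqref{vort} with $\eps=0$. Assume that $u(t,x,\cdot)$ is stable for every $(t,x)\in[0,T]\times\T$. For every $M>0$ there are $\delta,C>0$ such that, if
$$
0<\eps\leq\delta,\qquad\|\omega_0^\eps\|_{H^m}\leq M,\qquad\|\omega_0^\eps-\omega(0)\|_{H^1}\leq\delta,
$$
then the solution $\omega^\eps$ of \eqref{vort} with datum $\omega_0^\eps$ satisfies
\begin{equation}\label{conv}
\sup_{[0,T]}\|\omega^\eps\|_{H^m}\leq C,\qquad
\sup_{[0,T]}\|\omega^\eps-\omega\|_{H^1}\leq C\big(\|\omega_0^\eps-\omega(0)\|_{H^1}+\eps^2\big).
\end{equation}
If stability is assumed only at $t=0$, the same holds on an interval $[0,T']$, where $T'>0$ depends only on $\omega$.
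\end{theorem}

\begin{remark}\label{rem-main}
We comment on the scope of these statements.
\begin{itemize}
\item The assumptions are close to optimal. A growing mode at $\alpha=0$ makes the linearized hydrostatic equations ill-posed. A growing mode at some $\alpha\neq0$ rules out uniform estimates for the linearization of \eqref{vort}. Among non-degenerate profiles, this leaves only the marginal ones, which have a neutral mode and no growing mode. See Section~\ref{sec-rk}.
\item Stability is used only through the conclusion of Proposition~\ref{prop-sym}, which holds on a neighbourhood. Both theorems therefore remain true for an open set of profiles in $C^{n_0}([0,1])$ containing all the $0$-stable, respectively stable, profiles of that class. The integer $n_0$ is defined in Section~\ref{sec-av}.
\item Apart from the convex and concave cases, we do not treat marginal profiles, degenerate critical points, or critical points on a wall. We have not optimized $m_0$, and for convex data \cite{MW} needs less regularity.
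\item Smooth hydrostatic solutions can blow up in finite time \cite{Wong}. Theorem~\ref{thm2} applies as long as the solution remains smooth and stable.
\end{itemize}
\end{remark}

\subsection{Overview of the proof}

At horizontal frequency $k$, the linearization of \eqref{vort} at a shear flow $U$ is $\pa_tw+ikAw=0$, where
\begin{equation}\label{defA}
A=A(U,\alpha)=U+U''G_\alpha,\qquad\alpha=\eps k,
\end{equation}
acts on $\Hc=L^2(0,1;\C)$. Inner products are linear in the first argument. For a bounded self-adjoint operator $S$ on $\Hc$ we set
\begin{equation}\label{defQ}
Q_S(w)=-2\im\la SAw,w\ra=\la i(SA-A^*S)w,w\ra,
\end{equation}
so that $\frac{d}{dt}\la Sw,w\ra=-kQ_S(w)$. We look for a \emph{symmetrizer}, meaning an operator $S\geq1$ with $Q_S\geq0$ which depends smoothly on $(U,\alpha)$. For a convex profile, a multiple of $1/U''$ is a symmetrizer with $Q_S=0$. In general we do not look for a conserved energy. We make $Q_S$ strictly positive, a property which survives perturbation, as in the work of Kreiss \cite{Kr}.

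\medskip

\noindent{\bf A. Averaging.}
We construct an explicit $S_0\geq1$ such that, for bounded $\alpha$,
\begin{equation}\label{over}
\|U'w\|^2_{H^{-1}}+\|w\|^2_{H^{-3/2}}\lesssim Q_{S_0}(w)+C\|w\|^2_{H^{-2}} .
\end{equation}
Integrated in time, this says that averages of $w$ in $y$ gain half a derivative in $x$, up to the last term. By duality a source that is smooth in $y$ gains another half, which accounts for the full derivative in \eqref{K}.

The operator $S_0$ is built on the symbol $U'(y)\arctan\xi$. To see why critical points do no harm, take $U=y^2/2$ on the line. In the Fourier variable,
$$
A=-\tfrac12\pa_\xi^2+(\alpha^2+\xi^2)^{-1}
$$
is a Schr\"odinger operator with a \emph{repulsive} potential, and our symbol is a Morawetz multiplier for it, of the kind used by Lavine \cite{Lav}. The repulsion produces the $H^{-3/2}$ norm in \eqref{over}. It is a form of the vorticity depletion found in \cite{BM} and proved for steady shear flows in \cite{WZZ}; see also \cite{BCJ}. Commutator proofs of averaging lemmas appear in \cite{JLT}, and the conjugate operator method was applied to monotone shear flows in \cite{GNRS}. The arctangent is the ghost weight of \cite{Al}, used for inviscid damping in \cite{Zi}.

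\medskip

\noindent{\bf B. Removing the remainder.}
The last term in \eqref{over} is compact but not small. We add to $S_0$ multipliers which penalize the incoming waves, those whose frequency in $y$ decreases in modulus under the shear. For a stable profile, a generalized eigenfunction of $A$ with no incoming part vanishes. We combine this with a compactness argument, as in proofs of the limiting absorption principle \cite{WZZ}, and with the Kalman--Yakubovich--Popov lemma of control theory. The outcome is a correction of finite rank which removes the remainder.

\medskip

\noindent{\bf C. Variable profiles.}
We quantize the symbol $S(u(t,x,\cdot),\eps k)$ in $(x,k)$ and apply the sharp G\aa rding inequality. This gives a linear estimate without loss, uniformly in $\eps$, from which both theorems follow.

\subsection{Content of the rest of the paper}

Steps A, B and C are carried out in Sections~\ref{sec-av}, \ref{sec-sym} and~\ref{sec-lin}, and the theorems are proved in Section~\ref{sec-end}. In Section~\ref{sec-ex} we check the stability condition on classical profiles. Section~\ref{sec-rk} discusses its necessity.

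\section{Averaging estimates}\label{sec-av}

In this section we prove \eqref{over}, uniformly in $\alpha$, together with an estimate for incoming waves. No stability assumption is needed.

\subsection{Notation and bounds on the stream function}

Elements of $\Hc$ are extended by zero to $\R$, and an operator on $L^2(\R)$ also denotes its compression to $\Hc$. Profiles are extended to compactly supported functions by a fixed bounded linear operator. We write $\|\cdot\|$ for $L^2$ norms and set
$$
D=-i\pa_y,\qquad\lambda=(1+\alpha^2)^{1/2},\qquad\Lambda=(\lambda^2+D^2)^{1/2},\qquad|w|_s=\|\Lambda^sw\|_{L^2(\R)}.
$$
Let $\mathcal S^s$ be the class of symbols with $|\pa_y^j\pa_\xi^lp|\leq C_{jl}(\lambda+|\xi|)^{s-l}$, and $\Psi^s$ the class of their Weyl quantizations. We use the standard calculus \cite[Sections 18.5--18.6]{Ho}, which is uniform in $\lambda\geq1$. Operators in $\Psi^s$ are bounded from $|\cdot|_{r+s}$ to $|\cdot|_r$, and the symbol of a product has the expansion
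\begin{equation}\label{weyl}
p\,\#\,q\sim\sum_{j,l\geq0}\frac{(-1)^l}{(2i)^{j+l}\,j!\,l!}\;\pa_\xi^j\pa_y^lp\;\pa_y^j\pa_\xi^lq .
\end{equation}
The orders, and the lengths of the expansions, in Sections~\ref{sec-av} and~\ref{sec-sym} are bounded by an absolute constant. Hence there is an absolute integer $n_0\geq4$ such that the estimates involve at most $n_0$ derivatives of the profile. We may compute with smooth profiles and pass to $C^{n_0}$ by density.

Fix a non-degenerate $U_*\in C^{n_0}([0,1])$. The profile $U$ ranges in a small ball of $C^{n_0}$ centred at $U_*$, and constants are uniform on this ball. For $w\in\Hc$ we set
\begin{equation}\label{defD}
N_0=|w|_{-2},\qquad N_1=|U'w|_{-1},\qquad\Dc=\Dc(w)=\lambda N_1^2+|w|^2_{-3/2}.
\end{equation}
Since $\Lambda\geq\lambda$, we have
\begin{equation}\label{Dlow}
\lambda(N_0^2+N_1^2)\leq\Dc .
\end{equation}
A cutoff $\chi\in C_c^\infty(\R;[0,1])$ is \emph{admissible} if $U_*'\neq0$ on its support. In that case, for $U$ close enough to $U_*$, we can write $\chi=(\chi/U')U'$ and obtain
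\begin{equation}\label{adm}
|\chi w|_{-1}\leq C_\chi N_1 .
\end{equation}

Let $\phi=G_\alpha w$, extended by zero. Then, in $\mathcal D'(\R)$,
\begin{equation}\label{phi}
\phi=\Lambda^{-2}w+\phi_r,\qquad\phi_r=\Lambda^{-2}\big(\phi-\phi'(0)\delta_0+\phi'(1)\delta_1\big).
\end{equation}

\begin{lemma}\label{lem-phi}
Let $\chi$ be admissible. Uniformly in $\alpha\in\R$,
\begin{gather*}
\|\phi\|\lesssim N_0,\qquad|\chi\phi|_1\lesssim N_0+N_1,\\
|\phi'(0)|+|\phi'(1)|\lesssim\lambda^{1/2}\min(\lambda N_0,\,N_0+N_1).
\end{gather*}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem-phi}]
For $j\leq2$ let $[f]_j=\sum_{l\leq j}\lambda^{j-l}\|f^{(l)}\|_{L^2(0,1)}$. Extending $f$ to $\R$ by a Sobolev extension operator gives $|\la w,f\ra|\lesssim|w|_{-j}[f]_j$. By sine series, $[G_\alpha f]_2\lesssim\|f\|$. The first bound follows by duality. The second follows from the first, from \eqref{adm}, and from the identity
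$$
\|(\chi\phi)'\|^2+\alpha^2\|\chi\phi\|^2=\re\la\chi w,\chi\phi\ra+\|\chi'\phi\|^2 .
$$
Next, $\phi'(0)=\la w,e\ra$, where $e=\sinh(\alpha(1-y))/\sinh\alpha$, or $e=1-y$ if $\alpha=0$. We have $[e]_j\lesssim\lambda^{j-1/2}$, so $|\phi'(0)|\lesssim\lambda^{3/2}N_0$. By \eqref{nondeg} there is an admissible $\chi_0$ equal to $1$ near $0$, and $[(1-\chi_0)e]_2\lesssim1$. Hence
$$
|\phi'(0)|\leq|\la\chi_0w,e\ra|+|\la w,(1-\chi_0)e\ra|\lesssim\lambda^{1/2}N_1+N_0 .
$$
The wall $y=1$ is treated in the same way.
\end{proof}

\subsection{The smoothing estimate}

Choose $\theta\in C_c^\infty((0,1);[0,1])$ equal to $1$ near the critical points of $U_*$ in $[0,1]$, with $U_*''\neq0$ on $\supp\theta$. Define
\begin{equation}\label{defS0}
\begin{gathered}
a(\xi)=\arctan(\xi/\lambda),\qquad B=\tfrac12\big(U'a(D)+a(D)U'\big),\\
b=\frac{\theta}{|U''|}+1-\theta,\qquad S_0=B+M_0\,b .
\end{gathered}
\end{equation}
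The operator $B$ is uniformly bounded and $b\gtrsim1$. We fix the constant $M_0$ so that $S_0\geq1$.

\begin{proposition}\label{prop-av}
There are $c_0,C_0>0$ such that, for $U$ near $U_*$, $\alpha\in\R$ and $w\in\Hc$,
\begin{equation}\label{av}
Q_{S_0}(w)\geq c_0\Dc-C_0N_0^2,\qquad|Q_b(w)|\leq C_0N_0\Dc^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop-av}]
We start with $b$. Since $w=\alpha^2\phi-\phi''$ on $(0,1)$,
$$
Q_b(w)=-2\im\int_0^1bU''\phi\,\overline w\,dy=-2\im\int_0^1(bU'')'\,\phi\,\overline{\phi'}\,dy .
$$
On a fixed neighbourhood of the critical points of $U_*$, the function $bU''$ is locally constant. This is the cancellation of the convex theory. So there is an admissible $\chi$ equal to $1$ near the support of $(bU'')'$ in $[0,1]$, and Lemma~\ref{lem-phi} gives
$$
|Q_b(w)|\lesssim\|\phi\|\,|\chi\phi|_1\lesssim N_0\Dc^{1/2}.
$$

We turn to $B$. Let $V(\xi)=(\lambda^2+\xi^2)^{-1}$, and write $V$ also for $V(D)=\Lambda^{-2}$. By \eqref{phi},
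\begin{equation}\label{QB}
Q_B(w)=\la i[B,U]w,w\ra+\la i(BU''V-VU''B)w,w\ra-2\im\la U''\phi_r,Bw\ra,
\end{equation}
where all operators act on the line. Call an operator \emph{negligible} if its symbol lies in $U'\mathcal S^{-3}+\mathcal S^{-4}$, and write $\equiv$ for equality modulo this class. A negligible operator belongs to $\Psi^{-3}U'+\Psi^{-4}$, so its quadratic form is $O(N_1N_0+N_0^2)=O(N_0\Dc^{1/2})$.

\medskip

\noindent$\bullet$ \emph{The transport term.} By \eqref{weyl}, the symbol of $B$ is $U'a+r$ with $r\in\mathcal S^{-2}$. Modulo $\mathcal S^{-4}$, the symbol of $i[B,U]$ is
$$
U'\pa_\xi(U'a+r)-\tfrac1{24}U'''U'a'''\equiv U'^2a',
$$
and that of $U'a'(D)U'$ is $U'^2a'+\frac14(U''^2-U'U''')a'''$. Therefore
$$
i[B,U]\equiv U'a'(D)U'-\tfrac14U''a'''(D)U''.
$$
Since $a'=\lambda V$, the quadratic form of $U'a'(D)U'$ is $\lambda N_1^2$.

\medskip

\noindent$\bullet$ \emph{The self-consistent term.} Write $U''V=P_1+iP_2$ with $P_1,P_2$ self-adjoint. The symbol of $P_1$ is $U''V$ modulo $\mathcal S^{-4}$, and $P_2\in\Psi^{-3}$. We have
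$$
i(BU''V-VU''B)=i[B,P_1]-(BP_2+P_2B).
$$
The last operator is negligible. Modulo $\mathcal S^{-4}$, the commutator has the symbol $U'U'''a'V-U''^2aV'\equiv-U''^2aV'$.

The first two terms of \eqref{QB} thus add up to
\begin{equation}\label{main2}
\lambda N_1^2+\la\mu(D)U''w,U''w\ra+O(N_0\Dc^{1/2}),\qquad\mu=-aV'-\tfrac14a'''.
\end{equation}
The main point is that $\mu$ is positive. With $z=\xi/\lambda$, and using $z\arctan z\geq z^2/(1+z^2)$,
$$
\lambda^3\mu=\frac{2z\arctan z}{(1+z^2)^2}+\frac{1-3z^2}{2(1+z^2)^3}
\geq\frac{z\arctan z}{2(1+z^2)^2}+\frac1{2(1+z^2)^3}\gtrsim(1+z^2)^{-3/2}.
$$
Hence $\la\mu(D)U''w,U''w\ra\gtrsim|U''w|^2_{-3/2}$. By \eqref{nondeg} we can write $1=f_1U'+f_2U''$ on $[0,1]$ with $f_1,f_2$ bounded in $W^{2,\infty}(\R)$, so
$$
|w|_{-3/2}\lesssim N_1+|U''w|_{-3/2}.
$$
The sum of the two main terms in \eqref{main2} is therefore $\gtrsim\Dc$.

\medskip

\noindent$\bullet$ \emph{The boundary term.} We have $B-a(D)U'\in\Psi^{-1}$, so $|Bw|_{-1}\lesssim N_0+N_1$. Since $|\delta_0|_{-1}=|\delta_1|_{-1}\leq\lambda^{-1/2}$, Lemma~\ref{lem-phi} gives
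$$
|\phi_r|_1\lesssim\min(\lambda N_0,N_0+N_1)\leq(\lambda N_0)^{1/2}(N_0+N_1)^{1/2}.
$$
By \eqref{Dlow}, the last term of \eqref{QB} is $O(N_0^{1/2}\Dc^{3/4})$.

We add the contributions of $B$ and $M_0b$ and conclude by Young's inequality.
\end{proof}

\subsection{Incoming waves}

Fix a real, non-zero $g\in C_c^\infty(1,2)$. Let $\chi$ be an admissible cutoff whose support is an interval, and let $\sigma$ be the sign of $U_*'$ there. For $R\geq1$ we set
\begin{equation}\label{defJ}
\begin{gathered}
g_R(\xi)=R^{-1/2}g(\sigma\xi/R),\qquad h_R(\xi)=\int_{-\infty}^{\sigma\xi/R}g^2,\\
J_{\chi,R}=\chi\,h_R(D)\,\chi\geq0,\qquad\Ic_{\chi,R}(w)=\|g_R(D)(\chi w)\|^2 .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem-in}
Let $\alpha$ range in a bounded set. There are $c_\chi,C_\chi>0$ and a neighbourhood of $U_*$, all independent of $R$, such that for $U$ in this neighbourhood
$$
Q_{J_{\chi,R}}(w)\geq c_\chi\,\Ic_{\chi,R}(w)-C_\chi R^{-1/4}\,\Dc(w).
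$$
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem-in}]
Write $J=J_{\chi,R}$. Let $\tilde\chi$ be admissible and equal to $1$ near $\supp\chi$, with an interval as its support. Set $\tilde w=\tilde\chi w$, so that $|\tilde w|_{-1}^2\lesssim\Dc$. By \eqref{phi},
$$
\chi\phi=\chi V\tilde w+\phi_1,\qquad\phi_1=\chi V(1-\tilde\chi)w+\chi\phi_r .
$$
The operator $\chi V(1-\tilde\chi)$ is smoothing and Dirac masses belong to $H^{-3/4}$. Since $\alpha$ is bounded, Lemma~\ref{lem-phi} gives $|\phi_1|_{5/4}\lesssim N_0$. We have
$$
Q_J(w)=\la i[J,U]\tilde w,\tilde w\ra+\la i(JU''V-VU''J)\tilde w,\tilde w\ra-2\im\la h_R(D)U''\phi_1,\chi w\ra .
$$
The symbols $h_R$ and $g_R$ vanish for $|\xi|\leq R$. Thus $R^{1/4}h_R$ is bounded in $\mathcal S^{1/4}$ and $R^{1/8}g_R$ is bounded in $\mathcal S^{-3/8}$. The third term is then $O(R^{-1/4}|\phi_1|_{5/4}|\chi w|_{-1})$. In the second term the principal symbols cancel, so the operator lies in $R^{-1/4}\Psi^{-11/4}$. Both terms are $O(R^{-1/4}\Dc)$.

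Finally let $\rho=\tilde\chi\sigma U'+1-\tilde\chi$, so that $\rho\geq c_\chi>0$ on $\R$. Since $h_R'=\sigma g_R^2$, the operators $i[J,U]$ and $\chi g_R(D)\rho g_R(D)\chi$ have the same principal symbol $\chi^2\sigma U'g_R^2$. In both expansions the next term vanishes by symmetry. Their difference therefore lies in $R^{-1/4}\Psi^{-11/4}$, and the first term is at least $c_\chi\Ic_{\chi,R}(w)-CR^{-1/4}\Dc$.
\end{proof}

\section{Construction of the symmetrizer}\label{sec-sym}

The symmetrizer has to be compatible with the vertical transport $v\pa_y$. For a bounded operator $S$ on $\Hc$ and a real $\zeta\in C^{n_0}([0,1])$ with $\zeta(0)=\zeta(1)=0$, consider the form
\begin{equation}\label{defC}
\la\mathcal C(S,\zeta)w_1,w_2\ra=\la S(\zeta w_1'),w_2\ra+\la Sw_1,\zeta w_2'\ra,\qquad w_1,w_2\in H^1(0,1).
\end{equation}
Let $\Ac$ be the space of those $S$ for which $\|\mathcal C(S,\zeta)\|_{\mathcal L(\Hc)}\leq C\|\zeta\|_{C^{n_0}}$ for all such $\zeta$. Its norm is $\|S\|_{\mathcal L(\Hc)}$ plus the best constant $C$.

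By integration by parts, $\Ac$ contains multiplications by $C^1$ functions and operators with smooth kernels. It also contains the compression of any $P\in\Psi^0$. Indeed, for $w_1,w_2\in C_c^\infty(0,1)$, \eqref{defC} is the form of $P\zeta\pa_y-\pa_y\zeta P\in\Psi^0$. Since $\zeta$ vanishes at the walls, cutting off approximates any $w\in H^1(0,1)$ by such functions in the norm $\|w\|+\|\zeta w'\|$.

\begin{proposition}\label{prop-sym}
Let $U_*\in C^{n_0}([0,1])$.
\begin{enumerate}
\item If $U_*$ is $\alpha_*$-stable, there is a smooth map $(U,\alpha)\mapsto S\in\Ac$ with bounded derivatives, defined near $(U_*,\alpha_*)$ in $C^{n_0}\times\R$, such that
\begin{equation}\label{sym}
S=S^*\geq1\qquad\text{and}\qquad Q_S\geq0 .
\end{equation}
\item If $U_*$ is stable, there is such a map on $\mathcal U\times\R$, where $\mathcal U$ is a ball centred at $U_*$, and $\|D_U^j\pa_\alpha^lS\|_{\Ac}\leq C_{jl}(1+|\alpha|)^{-l}$ for all $j,l$.
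\end{enumerate}
\end{proposition}

If $U_*''$ does not vanish, a multiple of $1/|U''|$ works, by the computation of $Q_b$ above. From now on $U_*$ is non-degenerate and has no mode of wavenumber $\alpha_*$. We set $A_*=A(U_*,\alpha_*)$.

\subsection{Generalized eigenfunctions}

Choose countably many admissible cutoffs, whose supports are intervals, such that near each point of $[0,1]$ where $U_*'\neq0$ one of them equals $1$. List them in a sequence $(\chi_j)_{j\geq1}$ in which each occurs infinitely often. By Lemma~\ref{lem-in}, we can choose $R_j\geq j$ and a positive multiple $J_j$ of $J_{\chi_j,R_j}$ such that
\begin{equation}\label{Jj}
Q_{J_j}\geq\Ic_j-2^{-j-1}c_0\Dc,\qquad\Ic_j:=\Ic_{\chi_j,R_j}.
\end{equation}
This holds for $|\alpha-\alpha_*|\leq1$ and for $U$ in a neighbourhood of $U_*$ which depends on $j$.

Let $\Xc$ be the closure of $\Hc$ in $H^{-3/2}(\R)$. Its elements are supported in $[0,1]$, so it embeds compactly in $H^{-2}(\R)$. Each $\Ic_j$ is a continuous form on $H^{-2}(\R)$. By Lemma~\ref{lem-phi}, the maps $w\mapsto\phi\in\Hc$, $w\mapsto\phi'(0)$ and $w\mapsto\phi'(1)$ extend continuously to $\Xc$, and \eqref{phi} remains valid. In particular $A(U,\alpha)$ is bounded on $\Xc$. By the resolvent identity for $G_\alpha$, it depends continuously on $(U,\alpha)$ in $\mathcal L(\Xc)$.

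\begin{lemma}\label{lem-uniq}
Let $c\in\R$ and $w\in\Xc$. If $A_*w=cw$ and $\Ic_j(w)\to0$ as $j\to\infty$, then $w=0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem-uniq}]
We drop the stars. By \eqref{phi}, $\phi\in H^{1/2}(\R)$, and
$$
(U-c)w=-U''\phi\ \text{ on }\R,\qquad w=\alpha^2\phi-\phi''\ \text{ on }(0,1).
$$
We examine $\phi$ near each point $y_0\in[0,1]$, including the walls.

\medskip

\noindent$\bullet$ Suppose $U(y_0)\neq c$. Near $y_0$ we have $w=-U''\phi/(U-c)\in L^2$, so $\phi$ is in $H^{5/4}$ near $y_0$ by \eqref{phi}.

\medskip

\noindent$\bullet$ Suppose $U(y_0)=c$ and $U'(y_0)\neq0$. Let $\chi$ be any admissible cutoff equal to $1$ near $y_0$ whose support is an interval. Then $y_0$ is the only zero of $U-c$ in $\supp\chi$, so $(y-y_0)\chi w\in H^{1/2}$. This means that the smooth function $F(\xi)=e^{iy_0\xi}\widehat{\chi w}(\xi)$ satisfies $\int(1+|\xi|)|F'|^2d\xi<\infty$. Hence $|F(\xi)|^2\lesssim\log(2+|\xi|)$ and $\chi w\in H^{-3/4}$. The same holds with a slightly larger cutoff, so \eqref{phi} gives $\phi\in H^{5/4}$ near $\supp\chi$. In particular $\phi$ is H\"older continuous there, and we can divide by $U-c$:
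$$
\chi w=-\frac{\chi U''\phi}{U-c-i0}+\gamma\delta_{y_0}\qquad\text{for some }\gamma\in\C .
$$
Up to an $L^1$ function, the first term is a constant multiple of $\chi/(y-y_0-i\sigma0)$, where $\sigma$ is the sign of $U'(y_0)$. Its Fourier transform tends to $0$ as $\sigma\xi\to+\infty$. Thus $F(\xi)\to\gamma$ in this limit, and
$$
\lim_{R\to\infty}\Ic_{\chi,R}(w)=\frac{|\gamma|^2}{2\pi}\|g\|^2 .
$$
Taking for $\chi$ a member of the sequence $(\chi_j)$, we find $\gamma=0$.

\medskip

\noindent$\bullet$ Suppose $y_0\in Z_c$. On each side of $y_0$, $\phi$ solves
$$
\phi''=\Big(\alpha^2+\frac{U''}{U-c}\Big)\phi=\Big(\frac{2}{(y-y_0)^2}+O\Big(\frac1{|y-y_0|}\Big)\Big)\phi .
$$
This is a regular singular point with exponents $2$ and $-1$. As $\phi\in L^2$, the second exponent is excluded. So $\phi=O((y-y_0)^2)$ and $\phi'=O(|y-y_0|)$.

\medskip

We have shown that $\phi\in H^1(\R)$. It is supported in $[0,1]$, so it belongs to $H^1_0(0,1)$, and it solves \eqref{rayleigh}. As there is no mode, $\phi=0$. Then $w=0$ on $(0,1)$, and the first two cases show that $w=0$ near the walls.
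\end{proof}

\subsection{A lemma of linear algebra}

The next statement is a version of the Kalman--Yakubovich--Popov lemma. The proof is that of Rantzer \cite{Ra}.

\begin{lemma}\label{lem-kyp}
Let $q$ be a Hermitian form on a finite-dimensional complex Hilbert space $E$, and let $X,Y:E\to\C^n$ be linear. Assume that $q(w)>0$ for every $w\neq0$ such that $Xw$ and $Yw$ are linearly dependent over $\R$. Then there is a Hermitian matrix $P$ such that
$$
q(w)-2\im\la PYw,Xw\ra\geq0\qquad\text{for all }w\in E .
$$
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem-kyp}]
Identify $q$ with a self-adjoint operator. If the conclusion fails, the real affine space $\{q+i(X^*PY-Y^*PX):P=P^*\}$ does not meet the open cone of positive definite operators. By separation, there is a non-zero non-negative operator, which we write $\Gamma^2$ with $\Gamma=\Gamma^*$, such that
$$
\operatorname{tr}(\Gamma q\Gamma)\leq0,\qquad Y\Gamma^2X^*=X\Gamma^2Y^*.
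$$
The operators $L_\pm=(X\pm iY)\Gamma$ then satisfy $L_+L_+^*=L_-L_-^*$. Hence $L_+=L_-O$ for some unitary $O$ on $E$. Let $(e_l)$ be an orthonormal basis with $Oe_l=e^{2i\vartheta_l}e_l$, and set $w_l=\Gamma e_l$. Then $\cos\vartheta_l\,Yw_l=\sin\vartheta_l\,Xw_l$, and the $w_l$ are not all zero. So $\operatorname{tr}(\Gamma q\Gamma)=\sum_lq(w_l)>0$, a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-sym}}

Let $S_n=S_0+J_1+\dots+J_n\geq1$. By \eqref{av} and \eqref{Jj}, there are $c_1,C_1>0$, \emph{independent of $n$}, such that
\begin{equation}\label{QSn}
\begin{gathered}
Q_{S_n}(w)\geq\frac{c_0}4\Dc(w)+c_1\|w\|_\Xc^2+q_n(w),\\
q_n(w):=c_1\|w\|_\Xc^2+\sum_{j\leq n}\Ic_j(w)-C_1\|w\|^2_{H^{-2}}.
\end{gathered}
\end{equation}
This holds in a neighbourhood of $(U_*,\alpha_*)$ which depends on $n$. The form $q_n$ does not depend on $(U,\alpha)$. Let $(\varphi_j)\subset C_c^\infty(\R)$ be dense in $H^{3/2}(\R)$, and set
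$$
X_nw=(\la w,\varphi_j\ra)_{j\leq n},\qquad Y_nw=X_nA_*w .
$$

\subsubsection{Choice of $n$}
We claim that, for some $n$, we have $q_n(w)>0$ for every $w\in\Xc\setminus\{0\}$ such that $X_nw$ and $Y_nw$ are linearly dependent over $\R$. Otherwise there are $w_n\in\Xc$ and $\vartheta_n\in[0,2\pi]$ with
$$
\|w_n\|_{H^{-2}}=1,\qquad q_n(w_n)\leq0,\qquad\cos\vartheta_n\,Y_nw_n=\sin\vartheta_n\,X_nw_n .
$$
The sequence $(w_n)$ is bounded in $\Xc$. Along a subsequence, $\vartheta_n\to\vartheta$, and $w_n\to w$ weakly in $\Xc$ and strongly in $H^{-2}$. The limit satisfies
$$
w\neq0,\qquad\sum_{j\geq1}\Ic_j(w)\leq C_1,\qquad\cos\vartheta\,A_*w=\sin\vartheta\,w .
$$
Then $\cos\vartheta\neq0$, and this contradicts Lemma~\ref{lem-uniq}. We fix such an $n$.

\subsubsection{The correction of finite rank}
On the Hilbert space $\Xc$, the form $q_n-c_1\|\cdot\|_\Xc^2$ is compact. So there is an orthogonal projection $\Pi$ of finite rank such that $X_n=X_n\Pi$, $Y_n=Y_n\Pi$ and
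$$
q_n(w)\geq q_n(\Pi w)-\frac{c_1}2\|w\|_\Xc^2 .
$$
Apply Lemma~\ref{lem-kyp} on the range of $\Pi$, and use the resulting matrix $P$ to define on $\Hc$ the self-adjoint operator
$$
Kw=\sum_{j,l\leq n}P_{jl}\la w,\varphi_l\ra\,\varphi_j|_{(0,1)}.
$$
We have $Q_K(w)=-2\im\la PX_nAw,X_nw\ra$. Thus $q_n+Q_K\geq-\frac{c_1}2\|\cdot\|_\Xc^2$ at $(U_*,\alpha_*)$. By continuity of $A$ in $\mathcal L(\Xc)$, we have $q_n+Q_K\geq-c_1\|\cdot\|_\Xc^2$ nearby. By \eqref{QSn}, the operator $S'=S_n+K$ satisfies
\begin{equation}\label{strict}
Q_{S'}\geq\frac{c_0}4\Dc\qquad\text{near }(U_*,\alpha_*).
\end{equation}

\subsubsection{Positivity}
We now use the absence of growing modes. The operator $A_*$ is a compact perturbation of a self-adjoint operator on $\Hc$, so its non-real spectrum consists of eigenvalues. Such an eigenvalue, or its conjugate, would give a growing mode. Hence the spectrum of $A_*$ is real, and $\|e^{-isA_*}\|$ grows more slowly than any exponential.

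At $(U_*,\alpha_*)$, let $w(s)=e^{-isA_*}w$ and $\mathcal E(s)=\la S'w(s),w(s)\ra$. Since $S_n\geq0$ and $K$ has a smooth kernel, $\mathcal E(s)\geq-C\Dc(w(s))$. By \eqref{strict},
$$
\mathcal E'(s)=-Q_{S'}(w(s))\leq-\frac{c_0}4\Dc(w(s))\leq\frac{c_0}{4C}\,\mathcal E(s).
$$
If $\mathcal E(0)$ were negative, $|\mathcal E(s)|$ would grow exponentially, which is impossible. So $S'(U_*,\alpha_*)\geq0$.

By \eqref{av} and \eqref{Dlow}, $|Q_b|\leq C_0\Dc$. Thus $S=S'+\frac{c_0}{4C_0}b$ satisfies $Q_S\geq0$. It is bounded below by a positive constant at $(U_*,\alpha_*)$, hence also nearby. The operators $J_j$ and $K$ do not depend on $(U,\alpha)$, while $B$ and $b$ are smooth functions of $(U,\alpha)$ with values in $\Ac$. Multiplying $S$ by a constant proves (1).

\subsubsection{All wavenumbers}
By \eqref{av} and \eqref{Dlow}, $S_0$ itself satisfies \eqref{sym} when $\lambda\geq C_0/c_0$. It also satisfies the bounds in (2), because $\lambda^l\pa_\lambda^la$ is bounded in $\mathcal S^0$. The remaining values of $\alpha$ lie in a compact set, which we cover by finitely many of the neighbourhoods given by (1). The conditions \eqref{sym} are preserved by convex combinations, so a partition of unity in $\alpha$ proves (2). \qed

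\section{The linearized equation}\label{sec-lin}

We now let the profile depend on $(t,x)$.

\subsection{Operator-valued symbols}

Write $\la k\ra=(1+k^2)^{1/2}$. Let $\Mc^s$ be the class of maps $\mathsf p:\T\times\R\to\mathcal L(\Hc)$ such that $\|\pa_x^j\pa_k^l\mathsf p\|\leq C\la k\ra^{s-l}$ for $j\leq4$ and $l\leq2$. For $W:\T\to\Hc$ we set
$$
\Op(\mathsf p)W(x)=\sum_{k\in\Z}e^{ikx}\mathsf p(x,k)\widehat W(k),\qquad\|W\|_{(s)}=\|\la D_x\ra^sW\|_{L^2(\Omega)}.
$$
An operator is \emph{of order $-1$} if it is bounded from $\|\cdot\|_{(s-1)}$ to $\|\cdot\|_{(s)}$ for $s=0,1$. The following facts are classical. The second is the sharp G\aa rding inequality for systems \cite{LN}, which we prove by Friedrichs' symmetrization.

\begin{lemma}\label{lem-calc}
With constants depending only on the bounds on the symbols:
\begin{enumerate}
\item If $\mathsf p,\mathsf q\in\Mc^0$, then $\Op(\mathsf p)$ and $\Op(\pa_x\mathsf p)$ are bounded on $L^2(\Omega)$. The operators $\Op(\mathsf p)^*-\Op(\mathsf p^*)$ and $\Op(\mathsf p)\Op(\mathsf q)-\Op(\mathsf{pq})$ are of order $-1$.
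\item If $s\in\{0,1\}$, $\mathsf p\in\Mc^s$ and $\mathsf p=\mathsf p^*\geq0$, then
$$
\re\la\Op(\mathsf p)W,W\ra\geq-C\|W\|\,\|W\|_{(s-1)}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem-calc}]
In the Fourier basis, $\Op(\mathsf p)$ has the matrix $(\widehat{\mathsf p}(l-k,k))_{l,k}$. For $\mathsf p\in\Mc^0$ we have
$$
\|\widehat{\mathsf p}(n,k)\|\lesssim\la n\ra^{-4},\qquad
\|\widehat{\mathsf p}(n,l)-\widehat{\mathsf p}(n,k)\|\lesssim\la n\ra^{-4}\la l-k\ra\la k\ra^{-1}.
$$
The matrices of the two remainders in (1) are therefore $O(\la l-k\ra^{-3}\la k\ra^{-1})$, and (1) follows from Schur's test.

For (2), let $\tau(k)=k\la k\ra^{-1/2}$ and $\mathsf r(x,z)=\mathsf p(x,\tau^{-1}(z))$. For $|z-\tau(k)|\leq1$ and $j\leq2$ we have $\|\pa_z^j\widehat{\mathsf r}(n,z)\|\lesssim\la n\ra^{-4}\la k\ra^{s-j/2}$. Let $\eta\in C_c^\infty(-1,1)$ be real and even, with $\int\eta^2=1$. The operator
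$$
\int_\R\eta(\tau(D_x)-z)\,\mathsf r(x,z)\,\eta(\tau(D_x)-z)\,dz
$$
is non-negative. Its matrix is $\int\widehat{\mathsf r}(l-k,z)\,\eta_{lk}(z)\,dz$, where $\eta_{lk}(z)=\eta(\tau(l)-z)\eta(\tau(k)-z)$. With $d=|\tau(l)-\tau(k)|\lesssim|l-k|\la k\ra^{-1/2}$, we have
$$
\int\eta_{lk}\,dz=1+O(d^2),\qquad\int(z-\tau(k))\,\eta_{lk}\,dz=O(d).
$$
By Taylor's formula at $z=\tau(k)$, this matrix differs from that of $\Op(\mathsf p)$ by $O(\la l-k\ra^{-2}\la k\ra^{s-1})$. Schur's test concludes the proof.
\end{proof}

\subsection{An estimate without loss}

Let $\underline u:[0,T]\times\T\to C^{n_0}([0,1])$ be continuous. We call it the \emph{reference flow}, and we assume that
\begin{equation}\label{alt}
\begin{aligned}
&\text{either all the }\underline u(t,x)\text{ are stable and }\eps\in[0,1],\\
&\text{or all the }\underline u(t,x)\text{ are $0$-stable and }\eps=0 .
\end{aligned}
\end{equation}

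\begin{proposition}\label{prop-lin}
There is $\delta_0>0$, depending only on $\underline u$, with the following property. Let $T'\leq T$ and $\nu\in[0,1]$. Let $u,v$ be real functions such that, on $[0,T']$,
\begin{equation}\label{coef}
\sup_x\|u-\underline u\|_{C^{n_0}([0,1])}\leq\delta_0,\qquad\|(u,v,\pa_tu)\|_{C^{n_0+4}(\overline\Omega)}\leq M_1,\qquad v|_{y=0,1}=0 .
\end{equation}
If $w\in L^\infty(0,T';H^3)\cap W^{1,\infty}(0,T';H^1)$ solves
\begin{equation}\label{lin}
\pa_tw+u\pa_xw+v\pa_yw+(\pa_y^2u)\,\pa_xG_{\eps D_x}w-\nu\pa_x^2w=f,
\end{equation}
then, for $t\leq T'$,
$$
\|w(t)\|_{H^1}^2\leq C\Big(\|w(0)\|^2_{H^1}+\int_0^t\|f\|^2_{H^1}\,ds\Big),
$$
where $C$ depends only on $\underline u$, $T$ and $M_1$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop-lin}]
By compactness and Proposition~\ref{prop-sym}, we can find finitely many balls of $C^{n_0}$ carrying symmetrizers $S^{(j)}$, a smooth partition of unity $(\theta_j)$ on $[0,T]\times\T$, and $\delta_0>0$, such that under \eqref{coef} the profile $u(t,x,\cdot)$ lies in the $j$-th ball on $\supp\theta_j$. Set
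$$
\mathsf S_+(t,x,k)=\sum_j\theta_j(t,x)\,S^{(j)}(u(t,x,\cdot),\eps k),\qquad\mathsf A(t,x,k)=A(u(t,x,\cdot),\eps k).
$$
Define $\mathsf S_-$ by $\mathsf S_-w=\overline{\mathsf S_+\overline w}$. Since $A$ commutes with conjugation, $Q_{\mathsf S_-}\leq0$. Let $\mathsf S$ be a smooth convex combination of $\mathsf S_+$ and $\mathsf S_-$, equal to $\mathsf S_\pm$ for $\pm k\geq1/2$. Since $\eps\la\eps k\ra^{-1}\leq\la k\ra^{-1}$, the symbols $\mathsf S$, $\pa_t\mathsf S$, $\mathsf A$ and $\mathcal C(\mathsf S,v)$ are bounded in $\Mc^0$, uniformly in $\eps$. Moreover
$$
\mathsf S\geq1,\qquad\mathsf p:=ik(\mathsf{SA}-\mathsf A^*\mathsf S)\geq0\quad\text{for }|k|\geq1/2 .
$$
We multiply $\mathsf p$ by a cutoff which vanishes for $|k|\leq1/2$ and equals $1$ for $|k|\geq1$. This makes it non-negative for all real $k$ and does not change $\Op(\mathsf p)$.

Let $\mathcal R=\|w\|^2_{H^1}+\|f\|^2_{H^1}$. The operators $G_{\eps D_x}$ and $\pa_yG_{\eps D_x}$ are uniformly bounded on $L^2$. The usual transport estimates for $w$ and $\pa_yw$ thus give
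\begin{equation}\label{low}
\frac d{dt}\|w\|^2\lesssim\mathcal R,\qquad\frac d{dt}\|\pa_yw\|^2\lesssim\mathcal R .
\end{equation}
The function $W=\pa_xw$ solves
$$
\pa_tW+\Op(\mathsf A)\pa_xW+v\pa_yW-\nu\pa_x^2W=F,\qquad\|F\|^2\lesssim\mathcal R .
$$
It also satisfies $\|\pa_yW\|_{(-1)}\leq\|\pa_yw\|$ and $\|\pa_tW\|_{(-1)}\leq\|\pa_tw\|\lesssim\mathcal R^{1/2}+\nu\|\pa_xW\|$. Let $\Sigma=\Op(\mathsf S)$. As $\Sigma^*-\Sigma$ is of order $-1$,
$$
\frac d{dt}\re\la\Sigma W,W\ra=2\re\la\Sigma\pa_tW,W\ra+O\big(\mathcal R+\nu\|\pa_xW\|\|W\|\big).
$$
We insert the equation and apply Lemma~\ref{lem-calc} to each term.

\medskip

\noindent$\bullet$ For the term which loses a derivative, part (1) and an integration by parts in $x$, followed by part (2), give
$$
2\re\la\Sigma\Op(\mathsf A)\pa_xW,W\ra=\re\la\Op(\mathsf p)W,W\ra+O(\|W\|^2)\geq-C\|W\|^2 .
$$

\noindent$\bullet$ For the vertical transport, up to errors $O(\|\pa_yW\|_{(-1)}\|W\|)=O(\mathcal R)$, the quantity $2\re\la\Sigma(v\pa_yW),W\ra$ equals
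$$
\la\Op(\mathsf Sv)\pa_yW,W\ra+\la\Op(v\mathsf S)W,\pa_yW\ra=\la\Op(\mathcal C(\mathsf S,v))W,W\ra=O(\|W\|^2).
$$

\noindent$\bullet$ For the viscous term, part (2) applied to $\mathsf S-1$ gives
$$
2\nu\re\la\Sigma\pa_x^2W,W\ra\leq-2\nu\|\pa_xW\|^2+C\nu\|\pa_xW\|\|W\| .
$$

Altogether $\frac d{dt}\re\la\Sigma W,W\ra\lesssim\mathcal R$. By part (2) again, $\re\la\Sigma W,W\ra\geq\|W\|^2-C\|W\|\|w\|$. For a large constant $L$, the energy
$$
\re\la\Sigma W,W\ra+\|\pa_yw\|^2+L\|w\|^2
$$
is thus equivalent to $\|w\|^2_{H^1}$. We conclude by \eqref{low} and Gronwall's lemma.
\end{proof}

\section{Proof of Theorems~\ref{thm1} and~\ref{thm2}}\label{sec-end}

We set $m_0=n_0+9$ and take $m\geq m_0$. The function $\phi=G_{\eps D_x}\omega$ satisfies $\|\pa_y^j(\eps\pa_x)^l\phi\|\lesssim\|\omega\|$ for $j+l\leq2$. Higher derivatives in $y$ are obtained from $\pa_y^2\phi=-\eps^2\pa_x^2\phi-\omega$. By induction, uniformly in $\eps\in[0,1]$ and for integers $s\geq1$,
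\begin{equation}\label{BS}
\|\phi\|_{H^s}+\|u\|_{H^s}+\|v\|_{H^{s-1}}\lesssim\|\omega\|_{H^s},\qquad(u,v)=\bu_\eps[\omega].
\end{equation}
Since $G_{\eps D_x}-G_0=\eps^2\pa_x^2G_{\eps D_x}G_0$, we also have
\begin{equation}\label{cons}
\|\bu_\eps[\omega]-\bu_0[\omega]\|_{H^s}\lesssim\eps^2\|\omega\|_{H^{s+3}}.
\end{equation}
To construct solutions we use the regularized equation
\begin{equation}\label{visc}
\pa_t\omega+\bu_\eps[\omega]\cdot\nabla\omega=\nu\pa_x^2\omega,\qquad\nu\in[0,1].
\end{equation}

\subsection{Uniform bounds and stability}

We keep a reference flow satisfying \eqref{alt}. We say that $u$ is \emph{close to $\underline u$} if the first bound in \eqref{coef} holds. In the next two lemmas $T'\leq T$, and $C$ depends only on $\underline u$, $T$, $m$ and $M_2$.

\begin{lemma}\label{lem-Hm}
Let $\omega$ be a smooth solution of \eqref{visc} on $[0,T']$. If $\|\omega\|_{H^{m-1}}\leq M_2$ and $u$ is close to $\underline u$ on this interval, then $\sup_{[0,T']}\|\omega\|_{H^m}\leq C\|\omega(0)\|_{H^m}$.
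\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem-Hm}]
By \eqref{visc} and \eqref{BS}, $(u,v,\pa_tu)$ is bounded in $H^{m-3}\subset C^{n_0+4}$, so \eqref{coef} holds. Consider the products
\begin{equation}\label{prod}
\pa^\gamma u\;\pa_x\pa^{\beta-\gamma}\omega,\qquad\pa^\gamma v\;\pa_y\pa^{\beta-\gamma}\omega,\qquad0\neq\gamma\leq\beta,\quad|\beta|\leq m .
\end{equation}
All of them except $\pa_x^mv\,\pa_y\omega$ are bounded in $L^2$ by $C\|\omega\|_{H^m}$. Indeed, the factor with fewer derivatives is bounded in $L^\infty$ by $CM_2$, because $m\geq9$. The other one is bounded in $L^2$ by \eqref{BS} and $\pa_yv=-\pa_xu$. It follows that
$$
\frac d{dt}\|\pa^\beta\omega\|^2\leq C\|\omega\|^2_{H^m}\qquad\text{for }|\beta|\leq m,\quad\pa^\beta\neq\pa_x^m .
$$
For the remaining derivative, let $w=\pa_x^{m-1}\omega$. We have $\pa_x^{m-1}v=\pa_xG_{\eps D_x}w$ and $\pa_y\omega=\pa_y^2u+\eps^2\pa_x^2u$. So $w$ solves \eqref{lin} with
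\begin{align*}
f={}&-\sum_{j=1}^{m-1}\binom{m-1}{j}\pa_x^ju\,\pa_x^{m-j}\omega-\sum_{j=1}^{m-2}\binom{m-1}{j}\pa_x^jv\,\pa_y\pa_x^{m-1-j}\omega\\
&-\eps^2(\pa_x^2u)\,\pa_xG_{\eps D_x}w .
\end{align*}
The two sums and their first derivatives consist of products \eqref{prod} other than the exceptional one. The last term is bounded in $H^1$ by $C\|w\|$. Hence $\|f\|_{H^1}\leq C\|\omega\|_{H^m}$. Proposition~\ref{prop-lin} and Gronwall's lemma give the result.
\end{proof}

\begin{lemma}\label{lem-diff}
Let $\omega\in E^m_{T'}$ be a hydrostatic solution whose velocity $u$ is close to $\underline u$. Let $\tilde\omega\in E^m_{T'}$ solve \eqref{vort}, with $\eps$ as in \eqref{alt}. If both are bounded by $M_2$ in $H^{m-1}$, then
$$
\sup_{[0,T']}\|\tilde\omega-\omega\|_{H^1}\leq C\big(\|\tilde\omega(0)-\omega(0)\|_{H^1}+\eps^2\big).
$$
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem-diff}]
Let $w=\tilde\omega-\omega$ and $(u_w,v_w)=\bu_\eps[w]$. Since $\pa_y\omega=\pa_y^2u$, the function $w$ solves \eqref{lin} with $\nu=0$, $(u,v)=\bu_0[\omega]$ and
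$$
f=-u_w\,\pa_x\tilde\omega-v_w\,\pa_yw-(\bu_\eps[\omega]-\bu_0[\omega])\cdot\nabla\tilde\omega .
$$
By \eqref{BS} and the bound in $H^{m-1}$,
$$
\|v_w\pa_yw\|_{H^1}\lesssim\|\nabla v_w\|_{L^\infty}\|\pa_yw\|+\|v_w\|\,\|\pa_yw\|_{W^{1,\infty}}\leq C\|w\|_{H^1}.
$$
The other two terms are estimated by \eqref{BS} and \eqref{cons}. Thus $\|f\|_{H^1}\leq C(\|w\|_{H^1}+\eps^2)$, and we apply Proposition~\ref{prop-lin} and Gronwall's lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm1}}

Take $\eps=0$ and the reference flow $\underline u(t,x)=u_0(x,\cdot)$ on $[0,1]$. Choose $\delta_1\in(0,1]$ such that $\|\omega-\omega_0\|_{H^{m-1}}\leq\delta_1$ implies that $u$ is close to $\underline u$.

For fixed $\nu>0$, equation \eqref{visc} is solved by the usual iteration on the velocity field. Indeed, the linear transport-diffusion equation controls $\omega$ in $L^\infty_tH^m$ and $\pa_x\omega$ in $L^2_tH^m$ in terms of the datum and of $\|\bu\|_{L^1_tH^m}$. Conversely, by \eqref{BS},
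$$
\|\bu_0[\omega]\|_{L^1(0,t;H^m)}\lesssim t\|\omega\|_{L^\infty_tH^m}+\sqrt t\,\|\pa_x\omega\|_{L^2_tH^m}.
$$
For short times the iterates are thus bounded, and they contract in the same norms with $m=0$. The solution exists, and is smooth if the datum is, as long as its $H^m$ norm stays bounded.

Take a smooth datum within $2\delta$ of $\omega_0$ in $H^m$, where $\delta=\delta_1/4$. As long as $t\leq1$ and $\|\omega(t)-\omega_0\|_{H^{m-1}}\leq\delta_1$, Lemma~\ref{lem-Hm} bounds $\omega$ in $H^m$, and hence $\pa_t\omega$ in $H^{m-2}$, uniformly in $\nu$. By interpolation,
$$
\|\omega(t)-\omega_0\|_{H^{m-1}}\leq\delta_1/2+C\sqrt t .
$$
By continuity, these bounds hold on an interval $[0,T]$ which depends neither on $\nu$ nor on the datum. We approximate a given datum by smooth ones, let $\nu\to0$, and obtain by compactness a solution in $E^m_T$ whose velocity is close to $\underline u$. Uniqueness in $E^m_T$ and \eqref{lip} follow from Lemma~\ref{lem-diff} with $\eps=0$. \qed

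\subsection{Proof of Theorem~\ref{thm2}}

If stability holds on $[0,T]$, take $\underline u=u$. If it is only assumed at $t=0$, take $\underline u=u(0)$ and reduce $T$ so that $\sup_{t,x}\|u-\underline u\|_{C^{n_0}}\leq\delta_0/2$. For fixed $\eps>0$ the Euler solution depends continuously on its datum, so we may assume that $\omega_0^\eps$ is smooth.

By \eqref{BS} and \eqref{cons}, there is $\delta_1\in(0,1]$ such that $u^\eps$ is close to $\underline u$ whenever $\eps\leq\delta_1$ and
\begin{equation}\label{boot}
\|\omega^\eps(t)-\omega(t)\|_{H^{m-1}}\leq\delta_1 .
\end{equation}
If $\delta$ is small in terms of $M$, interpolation shows that \eqref{boot} holds strictly at $t=0$. On any interval $[0,T']\subset[0,T]$ where \eqref{boot} holds, Lemma~\ref{lem-Hm} with $\nu=0$ and Lemma~\ref{lem-diff} give \eqref{conv}, with constants independent of $\eps$, $\delta$ and $T'$. Interpolating between $H^1$ and $H^m$, we get
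$$
\sup_{[0,T']}\|\omega^\eps-\omega\|_{H^{m-1}}\leq C(\delta+\delta^2)^{1/(m-1)}\leq\delta_1/2
$$
for $\delta$ small enough. By continuity, \eqref{boot} and \eqref{conv} hold on $[0,T]$. \qed

\section{Application to classical profiles}\label{sec-ex}

We first make $0$-stability explicit, and then give stable profiles which are not convex. Both conditions are invariant under $U\mapsto\beta_1U+\beta_2$ with $\beta_1\neq0$.

\subsection{The Penrose condition}

Call \emph{special} the values of $U$ at $0$, at $1$ and at its critical points.

\begin{proposition}\label{prop-penrose}
A non-degenerate profile has no mode of wavenumber $0$ if and only if its special values are pairwise distinct and
$$
\mathcal P(c):=\int_0^1\frac{dy}{(U(y)-c-i0)^2}\neq0
$$
for every non-special $c$ with $\im c\geq0$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop-penrose}]
On a component of $(0,1)\setminus Z_c$, the functions
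$$
\phi_1=U-c,\qquad\phi_2=(U-c)\int^y\frac{dy'}{(U(y')-c-i0)^2}
$$
solve \eqref{rayleigh} with $\alpha=0$. For real $c$, this follows by passing to the limit from $c+i\eta$, after an integration by parts near the zeros of $U-c$. They span all the $H^1_{\rm loc}$ solutions. Indeed, a solution which vanishes on one side of a simple zero of $U-c$ is $C^1$ there, and vanishes on the other side by Gronwall's lemma.

If $c$ is not special, the Dirichlet conditions have a non-zero solution exactly when $\mathcal P(c)=0$. If $c$ is special, each component has an endpoint where $U=c$. There $\phi_2$ is unbounded (at a critical point) or has a non-zero limit (at a wall). So a mode is a multiple of $U-c$ on each component, and this multiple can be non-zero exactly when $U=c$ at both endpoints. Such a component exists if and only if $c$ is a repeated special value.
\end{proof}

For monotone $U$, the change of variables $\mathsf v=U(y)$ turns $\mathcal P$ into $\int(\mathsf v-c)^{-2}f(\mathsf v)\,d\mathsf v$, with $f=1/|U'|$. This is the Penrose function of a quasineutral plasma with distribution $f$.

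\subsection{Linear, hyperbolic and sinusoidal profiles}

\begin{proposition}\label{prop-sin}
Let $U$ be non-degenerate, with $U(0)\neq U(1)$ and $U''=-\kappa U$ for a real constant $\kappa<\pi^2$. Then $U$ is stable.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop-sin}]
The arguments are the classical ones of Rayleigh, Howard and Arnold. The operator $L=1-\kappa G_\alpha$ is positive definite and $A=UL$. Thus $LA$ is self-adjoint, and there is no growing mode.

Let $(c,\phi)$ be a neutral mode. If $\kappa c=0$, then $Z_c=\emptyset$ and $-\phi''+(\alpha^2-\kappa)\phi=0$, which is impossible. Let $\kappa c\neq0$. We claim that $\phi$ vanishes on $\{U=c\}$. The profile has at most one critical point. If $Z_c\neq\emptyset$, this point is the whole level set, and $\phi$ vanishes there to second order, as in Lemma~\ref{lem-uniq}. Otherwise, testing \eqref{rayleigh} with $\overline\phi$ and taking the imaginary part gives
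$$
\kappa c\sum_{U(y)=c}\frac{|\phi(y)|^2}{|U'(y)|}=0,
$$
which proves the claim. By Hardy's inequality, $\phi\in H^2$. On each component of $(0,1)\setminus\{U=c\}$, the function $F=\phi/(U-c)$ is bounded, and an integration by parts gives
$$
\int(U-c)^2\big(|F'|^2+\alpha^2|F|^2\big)\,dy=0 .
$$
So $F$ is constant on each component. It is continuous across simple zeros of $U-c$, and it vanishes at a wall where $U\neq c$. There is at least one such wall, and there are two if $Z_c\neq\emptyset$. Hence $\phi=0$.
\end{proof}

Theorems~\ref{thm1} and~\ref{thm2} therefore apply to the following data, once their vertical mean is subtracted. The Rayleigh condition covers none of these families.

\noindent$\bullet$ All data close in $H^m$ to the Couette flow $u=y$, by Remark~\ref{rem-main}. The function $\pa_y^2u_0$ may vanish and change sign in an arbitrary way.

\noindent$\bullet$ The data $u_0=y+\beta(x)(y-\frac12)^2$, for any smooth $\beta$. The profiles are convex where $\beta>0$, concave where $\beta<0$ and linear in between.

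\noindent$\bullet$ The data $u_0=\beta(x)\sin(3y-1)$, for any smooth $\beta>0$, and their small perturbations. Each profile has an interior maximum and an inflection point.

\section{On the stability assumptions}\label{sec-rk}

Suppose that $U$ has a growing mode $(c,\phi)$ of wavenumber $\alpha$. Then
$$
e^{ik(x-ct)}(\alpha^2\phi-\phi'')
$$
solves the linearization of \eqref{vort} at $U$ whenever $\eps k=\alpha$. If $\alpha=0$ and $\eps=0$, every $k$ is allowed, and no Sobolev estimate holds, even with a loss of derivatives \cite{Ren}. If $\alpha>0$, the growth rate along $\eps=\alpha/k$ is $\alpha\,\im c/\eps$, and no Sobolev estimate is uniform in $\eps$. Nonlinear versions of these facts are proved for particular profiles in \cite{Gr99,HKN}. We end with two examples.

\medskip

\noindent{\bf Example 1.} Let $U=\sin(\ell(y-\frac12))$. For $0<\ell<\pi$ this profile is stable by Proposition~\ref{prop-sin}. Let $\pi<\ell<2\pi$. Since $U$ is odd about $y=\frac12$, $\mathcal P(i\eta)$ is real for $\eta>0$, and it is negative for large $\eta$. Deforming the contour around $y=\frac12$, we find
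$$
\lim_{\eta\to0^+}\mathcal P(i\eta)=-\frac2\ell\cot\frac\ell2>0 .
$$
So there is a growing mode of wavenumber $0$. For $0<\ell<2\pi$ all these profiles have exactly one inflection point. The theorems hold up to the value $\ell=\pi$ at which the linearized equations become ill-posed.

\medskip

\noindent{\bf Example 2.} The Poiseuille flow $U=y(1-y)$ has the neutral mode $\phi=U$, with $\alpha=0$ and $c=0$. It is nevertheless covered, through the second alternative in Definition~\ref{def-stable}. A neutral mode is therefore not always an obstruction. We do not know what happens for marginal profiles with an inflection point.

\end{document}
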